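# Polynomial-time Estimation of Spherical Gaussian Mixtures with Exponentiated Kernels and Fisher Divergence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Imai et al. (2022) showed that raising a kernel density estimator to a power offsets its smoothing bias, and that the result can be handled through its score without being normalized. We apply a method with similar features to a computational problem in high-dimensional density estimation. We prove that every mixture of $k$ spherical Gaussians on $\mathbb R^d$ can be estimated to $L^1$ error $\varepsilon$ with sample size and running time polynomial in $d$, $k$ and $1/\varepsilon$. The weights, means and variances are unknown and unrestricted, and the variances may differ. The best earlier bounds known to us are quasi-polynomial, even for a known common variance. We also obtain polynomial-time score estimation, and recovery of the means at the optimal order of separation.

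## 1 Introduction

Mixtures of spherical Gaussians are among the basic models for density estimation and clustering. Writing $\phi_h$ for the density of $N(0,h^2I_d)$, the model is

$$
f(x)=\sum_{i=1}^k\pi_i\,\phi_{\sigma_i}(x-\mu_i),\qquad x\in\mathbb R^d. \tag{1}
$$

If computation is ignored, $\widetilde O(kd/\varepsilon^2)$ observations suffice for $L^1$ error $\varepsilon$ (Ashtiani et al., 2020). See Hundrieser and Manole (2026) for recent sharp statistical rates in location mixtures. Efficient algorithms exist for fixed $k$ (Moitra and Valiant, 2010), for well-separated means (Arora and Kannan, 2001), and for linearly independent means (Hsu and Kakade, 2013). For non-spherical components there are super-polynomial statistical query lower bounds (Diakonikolas et al., 2017).

To our knowledge, however, it has remained open whether (1) can be estimated in time polynomial in $(d,k,1/\varepsilon)$, even when every $\sigma_i$ equals one. The strongest results we know are the following.

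| Study | Conditions | Running time |
|---|---|---|
| Diakonikolas and Kane (2020) | $\sigma_i=1$ | $\mathrm{poly}(d)\,(k/\varepsilon)^{O(\log^2k)}$ |
| Gatmiry et al. (2024) | common variance, bounded means | quasi-polynomial |
| Chen et al. (2024) | well-conditioned covariances, bounded means | $d^{\mathrm{poly}(k/\varepsilon)}$ |
| Diakonikolas and Kane (2024) | $\sigma_i=1$, means in a ball of radius $O(\sqrt{\log k})$ | polynomial |
| Theorem 2 below | none | polynomial |

Our construction resembles the exponentiated kernel estimator $\hat f_h^{\,w}$ of Jewson and Rossell (2022). Imai et al. (2022) analyzed it in Fisher divergence and found that an exponent $w>1$ compensates for an enlarged bandwidth. For a single Gaussian, a case excluded by their Assumption D(e), the compensation is exact:

$$
\phi_{\sqrt w\,h}(x-\mu)^w\ \propto\ \phi_h(x-\mu). \tag{2}
$$

We use (2) with $w=2$, one component at a time. We learn a linear space of polynomial dimension that nearly contains an over-smoothed component, and we square its elements. The score of the resulting unnormalized model locates the mean accurately enough to repeat the construction at half the bandwidth. This gives three results.

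1. Every density (1) can be estimated in polynomial time (Theorem 2). So can its score, given a lower bound on the variances (Corollary 1).
2. Given the standard deviation $\sigma$ of a component of weight at least $a$, we find a short list containing a point within $34\sigma\sqrt{\log(1/a)}$ of its mean. No separation is needed (Theorem 1).
3. With unit variances, and weights and accuracy at least $1/\mathrm{poly}(k)$, the means can be recovered in polynomial time at separation $O(\sqrt{\log k})$ (Corollary 2). Smaller orders require super-polynomially many observations (Regev and Vijayaraghavan, 2017). Liu and Li (2022) need separation $(\log k)^{1/2+c}$, and Diakonikolas and Kane (2024) need all pairwise distances to be comparable.

Two lines of work are closely related. Compressing tensor powers one factor at a time is due to Liu and Li (2022) and Diakonikolas and Kane (2024). Refining centres along decreasing noise levels by means of an estimated score is due to Gatmiry et al. (2024).

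The difficulty in combining them is that light, distant components dominate high moments, and locating those components would bring still lighter ones into play. We address this in three ways. First, we use truncated cross-moments, which stay positive semidefinite and nearly of low rank wherever the other components lie. Second, we show that this structure survives unequal variances after a screening step. Third, each intermediate guarantee concerns one component and requires nothing about the accuracy achieved for the others.

We also borrow cross-moments of several views (Anandkumar et al., 2012), splitting by added noise (Neufeld et al., 2024), sum-of-squares models (Marteau-Ferey et al., 2020), and distance tests (Arora and Kannan, 2001).

Section 2 describes the method, Section 3 states the results, and Section 4 discusses their limits. All proofs are in the Supplemental Materials.

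## 2 Methodology

### 2.1 Settings and Fisher divergence

For a density $p$ and a positive function $q$, the Fisher divergence is

$$
J(p\|q)=\frac12\int|\nabla\log p-\nabla\log q|^2\,p .
$$

It does not depend on the normalization of $q$ (Hyvärinen, 2005). If $p$ is the density of $N(\mu,vI)$, then

$$
\mathbb E_{y\sim p}\,|y+v\nabla\log q(y)-\mu|^2=2v^2J(p\|q). \tag{3}
$$

A bound on $J$ that is free of $d$ therefore turns one observation, at distance about $\sqrt{vd}$ from $\mu$, into a much closer point.

### 2.2 The exponentiated kernel model

Our functions may depend on an auxiliary standard Gaussian vector $\xi$, independent of the data. Integrals of such functions are taken against $dx$ and the law of $\xi$.

Fix a centre $c\in\mathbb R^d$ and a bandwidth $h$. Let $\mathbb E_c$ denote expectation over $x\sim N(c,h^2I)$ and $\xi$. For a mean $\mu$, put

$$
\nu=\frac{\mu-c}{2h},\qquad \psi(x)=\exp\left\{\frac{\langle\nu,x-c\rangle}{h}-|\nu|^2\right\}.
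$$

The function $\phi_h(x-c)^{1/2}\psi(x)$ is proportional to the over-smoothed kernel $\phi_{\sqrt2h}(x-\mu)$, and (2) becomes

$$
\phi_h(x-c)\,\psi(x)^2=\phi_h(x-\mu). \tag{4}
$$

**Definition 1 (Dictionary).** A *dictionary* with centre $c$ and bandwidth $h$ is a vector-valued function $u(x,\xi)$ with $\mathbb E_c[uu^\top]\preceq I$. It has *size* at most $B\ge1$ if $B$ bounds $\sup|u|$, the dimensions of $u$ and $\xi$, and the cost of evaluating $u$. It *$\eta$-captures* $\mu$ if $\mathbb E_c(\psi-\beta^\top u)^2\le\eta$ for some $|\beta|\le1$.

Given dictionaries $u_1,\dots,u_n$ with centres $c_b$ and bandwidths $h_b$, let $g_b=\phi_{h_b}(\cdot-c_b)$ and $g=n^{-1}\sum_bg_b$. The model is

$$
p_A=\sum_{b=1}^n g_b\,u_b^\top A_bu_b,\qquad
A\in\mathcal A=\Big\{(A_b):A_b\succeq0,\ \sum_b\operatorname{tr}A_b\le1\Big\}. \tag{5}
$$

Each $p_A$ is a sum of squares. It satisfies $\int p_A\le1$ and $0\le p_A\le nB^2g$.

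### 2.3 The estimator

For each candidate standard deviation $\sigma$, we start with observations as centres and a bandwidth of order $\sigma\sqrt d$. Each round learns dictionaries around the current centres, fits (5), and obtains new centres from the fitted score through (3). The bandwidth is halved until it reaches $\sigma$. Finally, we fit (5) once more, using dictionaries from all candidate values of $\sigma$.

## 3 Theoretical Results

We establish, in order:

1. the construction of dictionaries (Section 3.1);
2. an optimality property of the fitted model (Section 3.2);
3. the location of a component (Section 3.3);
4. density estimation and its consequences (Section 3.4).

**Assumption D (Data).** The observations are independent with density (1). Only $d$ and $k\ge2$ are known.

**Assumption T (Target component).** Numbers $a\in(0,1/2]$ and $\sigma>0$ are given. Some component, called the target, has weight at least $a$, standard deviation $\sigma$, and unknown mean $\mu$.

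**Assumption M (Computation).** Real arithmetic, comparisons, elementary functions, and uniform or Gaussian draws have unit cost. A symmetric eigendecomposition has polynomial cost.

Assumption M is the usual real-number model and applies throughout. Assumption T is needed only for the intermediate results. The *cost* of a procedure counts both observations and operations. All polynomials below have absolute degree and coefficients.

### 3.1 Construction of dictionaries

**Proposition 1.** Under Assumptions D and T, let $c\in\mathbb R^d$, $h\ge\sigma$, $\Lambda\ge1$ and $\eta,\delta\in(0,1)$. One can construct a list of dictionaries with centre $c$ and bandwidth $h$, with cost and sizes at most $\mathrm{poly}(d,k,1/a,e^\Lambda,1/\eta,1/\delta)$, that has the following property. If $|\mu-c|\le2h\sqrt\Lambda$, then with probability at least $1-\delta$ one of them $\eta$-captures $\mu$.

*Proof.* See Section S2.1. ∎

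**Remark 1.** The exponent matters here. The proof multiplies polynomially many noisy factors. Because $\nu$ is half of $(\mu-c)/h$, each factor has noise variance at most $1/2$, and the product has second moment at most $e^{2\Lambda}$ in every direction. With $w=1$ and $h=\sigma$, the variance would exceed one, and this bound would grow exponentially in the number of factors.

### 3.2 Fitting the model

The next statement is an approximate form of the first-order condition for mixture likelihoods (Lindsay, 1983). The model need not be correct.

**Proposition 2.** Suppose we are given $n$ dictionaries of size at most $B$, numbers $\kappa,\delta\in(0,1]$, and independent observations from any density $f_0$. At cost $\mathrm{poly}(d,n,B,1/\kappa,1/\delta)$ one can find $\hat A\in\mathcal A$ such that, with probability at least $1-\delta$, the function $\hat p=p_{\hat A}+\kappa g$ satisfies

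$$
\int f_0\,\frac{p_A}{\hat p}\le1+\kappa\qquad\text{for all }A\in\mathcal A. \tag{6}
$$

*Proof.* See Section S2.2. ∎

### 3.3 Location of a component

Write $R(h)=34h\sqrt{\log(1/a)}$.

**Proposition 3.** In the setting of Proposition 1, one can construct a randomized map $\hat S(y,t)\in\mathbb R^d$ whose construction and evaluation cost $\mathrm{poly}(d,k,1/a,e^\Lambda,1/\delta)$. If $|\mu-c|\le2h\sqrt\Lambda$, then with probability at least $1-\delta$ the constructed map satisfies

$$
\mathbb P\{|\hat S(y,t)-\mu|\le R(h)\}\ge3/4
$$

for $t$ uniform on $[h^2,2h^2]$ and $y\mid t\sim N(\mu,(h^2+t)I)$.

*Proof.* See Section S2.3. ∎

The initial error enters the cost but not the radius $R(h)$. This allows the step to be iterated.

**Theorem 1 (Location).** Under Assumptions D and T, let $\delta\in(0,1)$. At cost $\mathrm{poly}(d,k,1/a,1/\delta)$ one can compute $\lceil(2/a)\log(4/\delta)\rceil$ points such that, with probability at least $1-\delta$, one of them is within $R(\sigma)$ of $\mu$.

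*Proof.* See Section S3.1. ∎

### 3.4 Density estimation

**Theorem 2 (Main result).** Under Assumption D, let $\varepsilon\in(0,1/2]$. At cost $\mathrm{poly}(d,k,1/\varepsilon)$ one can construct a positive function $\hat f$ such that

$$
\mathbb P\left\{\int|\hat f-f|\le\varepsilon\right\}\ge1-\varepsilon .
$$

On this event, the density $\hat f/\int\hat f$ has $L^1$ error at most $2\varepsilon$. The function $\hat f$ can be evaluated in polynomial time, and $\hat f/\int\hat f$ can be sampled in expected polynomial time.

*Proof.* See Section S3.2. ∎

**Corollary 1 (Score estimation).** Suppose also that all $\sigma_i\ge1$. At cost $\mathrm{poly}(d,k,1/\varepsilon)$ one can construct a function $\hat s$, computable in polynomial time, such that $\int|\hat s-\nabla\log f|^2f\le\varepsilon$ with probability at least $1-\varepsilon$.

**Corollary 2 (Optimal separation).** There is an absolute constant $C$ such that the following holds for $a,\varepsilon\in(0,1/2]$. Suppose Assumption D holds with all $\sigma_i=1$, all $\pi_i\ge a$, and

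$$
|\mu_i-\mu_j|\ge C\sqrt{\log\{1/(a\varepsilon)\}}\qquad(i\ne j).
$$

Then, up to relabelling, all means and weights can be estimated to error $\varepsilon$ at cost $\mathrm{poly}(d,1/a,1/\varepsilon)$, with probability at least $1-4\varepsilon$.

*Proof.* See Sections S3.3 and S3.4. ∎

## 4 Concluding Remarks

We have shown that spherical Gaussian mixtures can be estimated in polynomial time with no condition on their parameters. The trade-off between bandwidth and exponent makes the dictionaries learnable, and the Fisher divergence turns a rough unnormalized fit into better centres. Unlike Imai et al. (2022), we fit coefficients by likelihood rather than by the Hyvärinen score. The likelihood is concave on (5), and scores are nearly insensitive to the weights of separated components.

The result has limits. The degree of our polynomial is very large, so the procedure is not practical and we report no experiments. Its sample size is far above $kd/\varepsilon^2$. The estimate is also not itself a $k$-component mixture. We do not know whether either of the last two features can be removed in polynomial time.

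# Supplemental Materials

## S1 Notations

- $|\cdot|$ is the Euclidean norm and $\|\cdot\|$ the operator norm.
- $C$ and $c_0$ are positive absolute constants.
- $Z,Z',\xi_1,\xi_2,\dots$ are independent $N(0,I_d)$ vectors, and $\bar\xi=m^{-1}\sum_{j\le m}\xi_j$.
- $\iota(y)=(1,y)\in\mathbb R^{d+1}$.
- Every stage uses fresh observations and is analyzed conditionally on the earlier stages.

## S2 Proofs of the Propositions

### S2.1 Proof of Proposition 1

Rescale so that $\sigma=1$. The hypothesis is $|\nu|^2\le\Lambda$. We have $\mathbb E_c\psi^2=1$ and $\mathbb E_c\psi^4=e^{4|\nu|^2}$. Put

$$
m=\lceil2\Lambda^2/\eta\rceil,\qquad \theta^2=\frac{\eta}{64m},\qquad
Q=\left\lceil\frac{2k(d+1)e^{4\Lambda}}{a\theta^4}\right\rceil .
$$

**Step 1: Reduction.** It suffices to construct, at polynomial cost, a function $u$ of polynomial dimension $D'$ and evaluation cost, with $\mathbb E_c[uu^\top]=I$, such that with probability at least $a/2$

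$$
\beta=\mathbb E_c[\psi u]\quad\text{satisfies}\quad|\beta|^2\ge1-\eta/2. \tag{S1}
$$

Indeed, then $|\beta|\le1$ and $\mathbb E_c(\psi-\beta^\top u)^2\le\eta/2$. Replace $u$ by $u\mathbf 1\{|u|\le B_0\}$, where $B_0=2e^{2\Lambda}\sqrt{D'}/\eta$. This is a dictionary. By the Cauchy–Schwarz and Markov inequalities, the error increases by at most

$$
\mathbb E_c[\psi^2\mathbf 1\{|u|>B_0\}]\le e^{2\Lambda}\sqrt{D'}/B_0=\eta/2.
$$

Repeating the construction $\lceil(2/a)\log(1/\delta)\rceil$ times gives the proposition.

**Step 2: Low dimension.** Let $C_1\ge16$ be a large absolute constant, fixed in Step 3. Suppose $d<C_1\log Q$.

Let $u$ consist of the normalized Hermite polynomials in $(x-c)/h$ of degree at most $t=\lceil\log_2(2e^\Lambda/\eta)\rceil$. Their number is at most $2^{d+t}$, which is polynomial. The degree-$j$ part of $\psi$ has squared norm $e^{-|\nu|^2}|\nu|^{2j}/j!$. These terms sum over $j>t$ to at most $2^{-t}e^{\Lambda}\le\eta/2$, so (S1) holds.

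From now on assume $d\ge C_1\log Q$.

**Step 3: Two views and a screen.** Put

$$
\rho=(d^{-1}\log Q)^{1/4}\le1/2,\qquad s^2=1-\rho,\qquad v=1+s^2\le2.
$$

From an observation $X$, form $X^\pm=X\pm sZ$. Given component $i$, both views have law $N(\mu_i,v_iI)$ with $v_i=\sigma_i^2+s^2$. Corresponding coordinates have correlation

$$
r_i=\frac{\sigma_i^2-s^2}{\sigma_i^2+s^2}.
$$

Call component $i$ *regular* if $|v_i-v|\le\rho v/2$. The target is regular. A regular component has $|\sigma_i^2-1|\le\rho$, and hence

$$
0\le r_i\le\rho. \tag{S2}
$$

Apply Lemma S2 to the law of $X^+$ with $n=Q^9$, obtaining a set $\mathcal S$. Since $\rho^2d\ge\sqrt{C_1}\log Q$, the bound in that lemma is at most $2Q^{-8}$ for large $C_1$. The anchor $Y_0$ in the lemma comes from the target with probability at least $a$. By Markov's inequality and $Q\ge8$, with probability at least $3a/4$ the set $\mathcal S$ satisfies

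$$
\mathbb P(X^+\notin\mathcal S\mid\text{target})+\mathbb P(X^+\in\mathcal S,\ \text{irregular component})\le Q^{-7}. \tag{S3}
$$

We condition on such a set.

**Step 4: The recursion.** Put

$$
D=2kQ^6,\qquad H^2=D(d+1)e^{4\Lambda}/\theta^2\le a\theta^2Q^7 .
$$

Let $D_0=1$ and $D_j=\min\{D,(d+1)D_{j-1}\}$. We construct $D_j\times(d+1)D_{j-1}$ matrices $U_j$ with orthonormal rows, and define

$$
T_0=1,\qquad T_j=U_j(T_{j-1}\otimes I_{d+1}).
$$

Each $T_j$ has orthonormal rows. It is never stored, because $T_j\bigotimes_{l\le j}\iota(y_l)$ can be computed by $j$ successive multiplications with the $U_l$.

Suppose $U_1,\dots,U_{j-1}$ are known, where $j\le m$. From $X^+$ form

$$
y_l=\frac{X^+-c+\sqrt{mv}\,(\xi_l-\bar\xi)}{2h\sqrt m},\qquad
F=(T_{j-1}\otimes I)\bigotimes_{l\le j}\iota(y_l),
$$

and truncate:

$$
F^+=F\,\mathbf 1\{|F|\le H,\ X^+\in\mathcal S\}.
$$

Define $F^-$ from $X^-$ in the same way, with independent $\xi_l$. The matrix $M=\mathbb E[F^+(F^-)^\top]$ is symmetric, because the two views are exchangeable.

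Let $\hat M$ be its symmetrized empirical version from $N=4mQ^{14}$ observations. The rows of $U_j$ are eigenvectors for the $D_j$ largest eigenvalues of $\hat M$. The mean squared Frobenius error of $\hat M$ is at most $H^4/N$, so

$$
\|\hat M-M\|\le a\theta^2 \tag{S4}
$$

fails with probability at most $1/(4m)$. Thus (S3), and (S4) at every step, hold together with probability at least $9a/16\ge a/2$.

**Step 5: Moments under the target.** Under the target, Lemma S1 shows that the $y_l$ are independent $N(\nu/\sqrt m,\tau I)$ with $\tau=v/(4h^2)\le1/2$. Put $b=\iota(\nu/\sqrt m)$. Then

$$
\mathbb E[F\mid\text{target}]=b_j:=(T_{j-1}b^{\otimes(j-1)})\otimes b .
$$

For a unit vector $(z_0,z)\in\mathbb R^{d+1}$, the Cauchy–Schwarz inequality gives

$$
\mathbb E(z_0+\langle z,y_l\rangle)^2
\le\Big(z_0^2+\frac{|z|^2}2\Big)\Big(1+\frac{2|\nu|^2}m\Big)+\frac{|z|^2}2
\le1+\frac{2\Lambda}m .
$$

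By independence, the second-moment matrix of $\bigotimes_l\iota(y_l)$ is a tensor power. Since $\|T_{j-1}\|\le1$, it follows that

$$
\|\mathbb E[FF^\top\mid\text{target}]\|\le e^{2\Lambda}.
$$

As $F$ has dimension at most $D(d+1)$, Markov's inequality gives $\mathbb P(|F|>H\mid\text{target})\le\theta^2e^{-2\Lambda}$.

Let $\bar b_j=\mathbb E[F^+\mid\text{target}]$. Using (S3) and the Cauchy–Schwarz inequality in each direction, we obtain

$$
|\bar b_j-b_j|\le e^\Lambda(\theta^2e^{-2\Lambda}+Q^{-7})^{1/2}\le\sqrt2\,\theta. \tag{S5}
$$

**Step 6: The spectrum.** Let $G(x)=\mathbb E[F^+\mid X^+=x]$. Then $|G|\le H$ and $M=\mathbb E[G(X^+)G(X^-)^\top]$. Let $M_0$ be the contribution of the regular components to this expectation. By (S3),

$$
\|M-M_0\|\le Q^{-7}H^2\le a\theta^2. \tag{S6}
$$

Let $G_{i,\alpha}$, for $\alpha\in\mathbb N_0^d$, be the coefficients of $G$ in the orthonormal Hermite basis of $N(\mu_i,v_iI)$. Mehler's formula states that the basis functions with indices $\alpha$ and $\alpha'$, evaluated at $X^+$ and $X^-$, have expected product $r_i^{|\alpha|}\mathbf 1\{\alpha=\alpha'\}$. Here $|\alpha|=\sum_l\alpha_l$. Therefore

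$$
M_0=\sum_{i\ \mathrm{regular}}\pi_i\sum_\alpha r_i^{|\alpha|}G_{i,\alpha}G_{i,\alpha}^\top,
\qquad\sum_\alpha|G_{i,\alpha}|^2\le H^2 .
$$

By (S2), every term is positive semidefinite. Keeping only the target's term with $\alpha=0$ gives

$$
M_0\succeq a\,\bar b_j\bar b_j^\top. \tag{S7}
$$

The number of indices with $\rho^{|\alpha|}\ge1/Q$ is at most

$$
Q^4\sum_\alpha\rho^{4|\alpha|}=Q^4(1-\rho^4)^{-d}\le Q^4e^{2d\rho^4}=Q^6.
$$

These indices contribute to $M_0$ a matrix of rank at most $kQ^6=D/2$. The remaining indices contribute a positive semidefinite matrix of trace at most $H^2/Q$. Consequently, when $M_0$ has more than $D$ rows, its $(D+1)$-th largest eigenvalue satisfies

$$
\lambda_{D+1}(M_0)\le\frac{H^2/Q}{D/2}\le a\theta^2. \tag{S8}
$$

No information about the other means has been used.

Let $z$ be a unit vector orthogonal to the rows of $U_j$, if one exists. By (S4) and (S6), $\|\hat M-M_0\|\le2a\theta^2$. Then (S7), (S8) and Weyl's inequality yield

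$$
a\langle z,\bar b_j\rangle^2\le z^\top M_0z\le\lambda_{D+1}(\hat M)+2a\theta^2\le5a\theta^2 .
$$

Together with (S5), this gives

$$
|(I-U_j^\top U_j)b_j|\le(\sqrt5+\sqrt2)\theta\le4\theta. \tag{S9}
$$

**Step 7: Conclusion.** By (S9) and Pythagoras' theorem,

$$
|T_jb^{\otimes j}|^2=|U_jb_j|^2\ge|b|^2\,|T_{j-1}b^{\otimes(j-1)}|^2-16\theta^2 .
$$

Since $|b|\ge1$, induction gives $|T_mb^{\otimes m}|^2\ge|b|^{2m}(1-16m\theta^2)$. Define

$$
u(x,\xi)=T_m\bigotimes_{l\le m}\iota(z_l),\qquad z_l=\frac{x-c}{h\sqrt m}+\xi_l-\bar\xi .
$$

Under $\mathbb E_c$, the $z_l$ are independent standard Gaussians by Lemma S1. Hence $\mathbb E_c[uu^\top]=T_mT_m^\top=I$.

Moreover $\psi=e^{-|\nu|^2}\prod_le^{\langle\nu,z_l\rangle/\sqrt m}$, so $\beta=e^{-|\nu|^2/2}T_mb^{\otimes m}$. Using $\log(1+x)\ge x-x^2/2$, we conclude that

$$
|\beta|^2\ge e^{-|\nu|^2}\Big(1+\frac{|\nu|^2}m\Big)^m(1-16m\theta^2)
\ge1-\frac{\Lambda^2}{2m}-16m\theta^2\ge1-\frac\eta2 .
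$$

This is (S1). All dimensions, sample sizes and operation counts are polynomial in $Q$. ∎

### S2.2 Proof of Proposition 2

Attach an independent $\xi$ to each observation, and consider the concave function

$$
L(A)=\mathbb E\log(\kappa+p_A/g).
$$

One observation gives an unbiased estimate of its gradient, with Frobenius norm at most $\Gamma=nB^2/\kappa$. The convex set $\mathcal A$ contains $0$ and lies in the unit Frobenius ball. Projection onto it needs only eigendecompositions and a projection of the eigenvalues onto a simplex.

Run projected stochastic gradient ascent from $0$ for $N$ steps of size $1/(\Gamma\sqrt N)$, and let $\hat A$ be the average iterate. Under the conditions just listed, the standard guarantee is $\mathbb E[\max L-L(\hat A)]\le\Gamma/\sqrt N$ (Nemirovski et al., 2009).

Put $\lambda=\kappa/(2\Gamma^2)\le1/2$. For polynomial $N$, Markov's inequality gives $\max L-L(\hat A)\le\kappa\lambda/2$ with probability at least $1-\delta$.

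On this event, fix $A$ and put $W=(p_A-p_{\hat A})/\hat p\in[-1,\Gamma]$. Since $\log(1+x)\ge x-x^2$ for $x\ge-1/2$,

$$
\frac{\kappa\lambda}2\ge L(\hat A+\lambda(A-\hat A))-L(\hat A)=\mathbb E\log(1+\lambda W)\ge\lambda\mathbb EW-\lambda^2\Gamma^2 .
$$

Thus $\mathbb EW\le\kappa$. As $p_{\hat A}\le\hat p$, (6) follows. ∎

### S2.3 Proof of Proposition 3

**Construction.** Apply Proposition 1 with $\eta=1/(32\Lambda^2)$. Then apply Proposition 2 with $\kappa=1$ to the observations $X+\sqrt{h^2-\sigma^2}\,Z$, whose density is at least $a\phi_h(\cdot-\mu)$. Allow each step failure probability $\delta/2$.

All the dictionaries have the same centre and bandwidth. Therefore

$$
\hat p=\phi_h(x-c)\,r(x,\xi),\qquad1\le r\le B_1:=B^2+1,\qquad\int\hat p\le2 .
$$

Let $q$ be the density proportional to $\phi_h(x-c)\,\mathbb E_\xi r(x,\xi)$, and let $p=\phi_h(\cdot-\mu)$.

**A bound on the Kullback–Leibler divergence.** Let $(u,\beta)$ capture $\mu$, and write $\mathbb E_\mu$ for expectation over $x\sim p$ and $\xi$. Taking the single block $\beta\beta^\top$ in (6) gives

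$$
\mathbb E_\mu[(\beta^\top u)^2/r]\le2/a.
$$

Let $\mathcal E=\{|\beta^\top u|<\psi/2\}$. By (4), $\mathbb P_\mu(\mathcal E)=\mathbb E_c[\psi^2\mathbf 1_{\mathcal E}]\le4\eta$. Under $\mathbb E_\mu$, the variable $\log\psi^2$ is $N(2|\nu|^2,4|\nu|^2)$, so its second moment is at most $8\Lambda^2$. The Jensen and Cauchy–Schwarz inequalities give

$$
\begin{aligned}
\mathrm{KL}(p\|q)&\le\log2+\mathbb E_\mu\log(\psi^2/r)\\
&\le\log2+\mathbb E_\mu\log\{1+4(\beta^\top u)^2/r\}+\mathbb E_\mu[|\log\psi^2|\mathbf 1_{\mathcal E}]\\
&\le\log2+\log(1+8/a)+1\ \le\ 7\log(1/a).
\end{aligned}
$$

**The score.** Let $p_t=p*\phi_{\sqrt t}$ and $q_t=q*\phi_{\sqrt t}$, and define

$$
S(y,t)=y+(h^2+t)\nabla\log q_t(y).
$$

For $(y,t)$ as in the proposition, (3) and Lemma S4 give

$$
\mathbb E|S-\mu|^2\le\frac{2(3h^2)^2}{h^2}\int_{h^2}^{2h^2}J(p_t\|q_t)\,dt\le126h^2\log(1/a).
$$

Hence $|S-\mu|\le32h\sqrt{\log(1/a)}$ with probability at least $7/8$.

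**Evaluation.** Put $\omega^2=h^2t/(h^2+t)\ge h^2/2$ and $x=c+h^2(y-c)/(h^2+t)+\omega Z$. Completing the square shows that $q_t(y)\propto\phi_{\sqrt{h^2+t}}(y-c)\,\mathbb E\,r(x,\xi)$. Differentiating the Gaussian density of $x$ with respect to $y$ yields

$$
S(y,t)=c+\frac{h^2}{\omega}\,\frac{\mathbb E[r(x,\xi)Z]}{\mathbb E[r(x,\xi)]}.
$$

The normalizing constant of $q$ does not appear.

Define $\hat S$ by replacing both expectations with averages of $N$ simulations. Both denominators are at least one, and $|\mathbb E[rZ]|\le B_1$. Hence

$$
\mathbb E|\hat S-S|\le\sqrt2\,h\,(B_1\sqrt d+B_1^2)/\sqrt N\le h/8
$$

for $N\ge512dB_1^4$. Thus $|\hat S-S|\le h$ with probability at least $7/8$. Since $h\le2h\sqrt{\log(1/a)}$, the proposition follows. ∎

## S3 Proofs of the Theorems and Corollaries

### S3.1 Proof of Theorem 1

For $0\le l\le l_0=\lceil\log_2\sqrt d\rceil$, put

$$
h_l=2^l\sigma,\qquad\delta_l=2^{-l-2}\delta,\qquad n_l=\lceil(2/a)\log(1/\delta_l)\rceil .
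$$

We construct lists $\mathcal C_l$ of $n_l$ points. Call $\mathcal C_l$ *successful* if it has a point within $R(h_l)$ of $\mu$.

Let $\mathcal C_{l_0}$ consist of observations. Each is within $\sigma\sqrt{2d}\le R(h_{l_0})$ of $\mu$ with probability at least $a/2$. So this list fails with probability at most $\delta_{l_0}$.

Suppose $\mathcal C_{l+1}$ is successful. Write $h=h_l$, $n=n_{l+1}$ and $\Lambda=36^2\log(8n/a)$. For each $c\in\mathcal C_{l+1}$, construct $\hat S_c$ by Proposition 3 with failure probability $\delta_l/n$. Then process each of $n_l$ fresh observations $X$ as follows.

1. Form $X^\pm=X\pm\sigma Z$, and let $c$ be the point of $\mathcal C_{l+1}$ nearest to $X^+$.
2. Draw $t$ uniformly from $[h^2,2h^2]$, and set $y=X^-+\sqrt{h^2+t-2\sigma^2}\,Z'$.
3. Put $\hat S_c(y,t)$ in $\mathcal C_l$.

Under the target, $X^+$ and $X^-$ are independent $N(\mu,2\sigma^2I)$. Lemma S3 and a union bound show that, with probability at least $7/8$,

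$$
|c-\mu|\le R(2h)+4\sigma\sqrt{\log(8n)}\le2h\sqrt\Lambda .
$$

The pair $(y,t)$ is independent of $c$ and has the law required by Proposition 3. Thus, if no construction failed, each observation gives a point within $R(h)$ of $\mu$ with probability at least $a\cdot\frac78\cdot\frac34\ge a/2$.

The round therefore fails with probability at most $2\delta_l$, and $\sum_l2\delta_l\le\delta$. In every round $e^\Lambda$ is polynomial in $(d,1/a,1/\delta)$, which bounds the cost. Return $\mathcal C_0$. ∎

### S3.2 Proof of Theorem 2

Put $\kappa=\varepsilon^4/196$ and $a=\kappa/k$. Call a component *heavy* if its weight is at least $a$. The other components have total weight at most $\kappa$.

**A procedure for a given $\sigma$.** Run Theorem 1 with $\delta=\kappa/k$. At each returned point, run Proposition 1 with

$$
h=\sigma,\qquad\Lambda=17^2\log(1/a),\qquad\eta=\kappa^2/4,\qquad\delta=\kappa/k.
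$$

If component $i$ is heavy and $\sigma_i=\sigma$, some resulting dictionary $\eta$-captures $\mu_i$ with probability at least $1-2\kappa/k$. The procedure uses at most $N_1=\mathrm{poly}(d,k,1/\varepsilon)$ observations, whatever $\sigma$ is.

**Candidate values of $\sigma$.** Draw two pilot samples, each of size $\lceil a^{-1}\log(2k/\kappa)\rceil$. With probability at least $1-\kappa$, every heavy component appears in both.

The distance between the first observations from component $i$ in the two samples has the law of $\sqrt2\sigma_i|Z|$. By considering one coordinate, it is below $\kappa\sigma_i/k$ with probability at most $\kappa/k$. By Markov's inequality, it exceeds $\sigma_i\sqrt{2dk/\kappa}$ with probability at most $\kappa/k$. Hence, with probability at least $1-3\kappa$, every heavy $\sigma_i$ is within a factor $2dk/\kappa$ of some pairwise distance.

Around each pairwise distance, cover this range by a geometric grid of ratio $1+\zeta$. Run the procedure at every grid value. For each heavy $i$, Pinsker's inequality shows that some grid value $\sigma_i'$ satisfies

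$$
\int|\phi_{\sigma_i}-\phi_{\sigma_i'}|\le C\sqrt d\,\zeta\le\frac{\kappa}{kN_1},
$$

for a suitable inverse-polynomial $\zeta$. The grid has polynomial size.

Replacing $\sigma_i$ by $\sigma_i'$ changes the law of $N_1$ observations by at most $\kappa/k$ in total variation. So, with probability at least $1-6\kappa$ in total, every heavy $\mu_i$ is $\eta$-captured by a dictionary of bandwidth $\sigma_i'$.

**Approximation.** If $(u,\beta)$ $\eta$-captures a mean, the Cauchy–Schwarz inequality gives

$$
\mathbb E_c|\psi^2-(\beta^\top u)^2|\le2\sqrt\eta=\kappa .
$$

Form (5) from all the dictionaries. Define $A^*\in\mathcal A$ by adding $\pi_i\beta_i\beta_i^\top$ to the block that captures $\mu_i$, for each heavy $i$. By (4), the light components, the rounding of variances and the capture error together give

$$
\int|f-p_{A^*}|\le3\kappa .
$$

**The final fit.** Apply Proposition 2 to observations from $f$, with $\delta=\kappa$. Put $f_*=\min(f,p_{A^*})$, so that $\int f_*\ge1-3\kappa$ and $f_*^2\le fp_{A^*}$. By (6) and $\int\hat p\le1+\kappa$,

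$$
\int\frac{(f_*-\hat p)^2}{\hat p}\le(1+\kappa)-2(1-3\kappa)+(1+\kappa)=8\kappa .
$$

The Cauchy–Schwarz inequality now gives $\int|f-\hat p|\le3\kappa+4\sqrt\kappa\le7\sqrt\kappa$, where the integral includes $\xi$.

Draw one value $\xi^*$ and set $\hat f(x)=\hat p(x,\xi^*)$. By Markov's inequality, the total failure probability is at most $7\kappa+7\sqrt\kappa/\varepsilon\le\varepsilon$. Normalization changes $\hat f$ in $L^1$ by $|1-\int\hat f|\le\varepsilon$.

Finally, $\hat f$ is explicit and satisfies $\kappa g\le\hat f\le(nB^2+\kappa)g$, with $n$ and $B$ polynomial. Rejection sampling from $g$ therefore takes expected polynomial time. ∎

### S3.3 Proof of Corollary 1

Apply Theorem 2 with accuracy $\gamma=\{\varepsilon/(42d)\}^3$. Put $t=\gamma^{1/2}$ and $H=\gamma^{-1/6}$. Let $[\cdot]$ denote clipping to $[-H,H]$, and let $\Delta_j$ be the forward difference quotient with step $t$ in coordinate $j$. Define

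$$
\hat s_j=[\Delta_j\hat f/\hat f],\qquad s_j=\partial_j\log f.
$$

The function $s_j$ is a conditional mean of the component scores, so $\int s_j^4f\le3$. Also $\int|\partial_j^2f|\le1$. Pointwise,

$$
\hat f\,|\hat s_j-[s_j]|\le|\Delta_j(\hat f-f)|+|\Delta_jf-\partial_jf|+f|s_j-[s_j]|+H|f-\hat f|.
$$

Integrate, and replace the weight $\hat f$ by $f$ at a cost of $2H\gamma$. This gives

$$
\int f|\hat s_j-[s_j]|\le\frac{2\gamma}t+t+\frac3{H^3}+3H\gamma\le9\sqrt\gamma .
$$

Consequently $\int f(\hat s_j-s_j)^2\le36H\sqrt\gamma+6/H^2=42\gamma^{1/3}$. Summing over $j$ completes the proof. ∎

### S3.4 Proof of Corollary 2

Put $\ell=\log\{1/(a\varepsilon)\}$, and note that $k\le1/a$. Theorem 1 with $\delta=a\varepsilon$ gives a list of size $O(\ell/a)$. With probability at least $1-\varepsilon$, it has a point within $R(1)$ of every mean.

Draw $\lceil\ell/a\rceil$ observations and retain their nearest list points. With probability at least $1-2\varepsilon$, every component is represented and, by Lemma S3, each retained point is within $R_1=O(\sqrt\ell)$ of the mean that generated it.

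Let $\Delta_{ij}=|\mu_i-\mu_j|$ and $\Delta=\min_{i\ne j}\Delta_{ij}$. For large $C$ we have $\Delta>4R_1$. Grouping retained points at distance at most $2R_1$ then identifies the $k$ components. Choose one representative per group, and let $V_i$ be its Voronoi cell.

By Lemma S3, an observation from component $j\ne i$ falls in $V_i$ with probability at most $e^{-\Delta_{ij}^2/32}$. Since $|\mathbb E[Z\mathbf 1_{\mathcal E}]|\le\mathbb P(\mathcal E)^{1/2}$ for every event $\mathcal E$,

$$
|\mathbb P(X\in V_i)-\pi_i|\le ke^{-\Delta^2/32},
$$

$$
|\mathbb E[(X-\mu_i)\mathbf 1_{V_i}]|\le\sqrt k\,e^{-\Delta^2/64}+\max_{j\ne i}(\Delta_{ij}+1)e^{-\Delta_{ij}^2/64}.
$$

Both bounds are at most $a\varepsilon/8$ for large $C$. The same estimate shows that $\mathbb E[|X-\mu_i|^2\mathbf 1_{V_i}]=O(d)$.

With polynomially many observations, Chebyshev's inequality puts the empirical versions of all these cell probabilities and first moments within $a\varepsilon/8$ of their expectations, with probability at least $1-\varepsilon$. The cell frequencies and cell averages then have error at most $\varepsilon$. ∎

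## S4 Lemmas

**Lemma S1 (Splitting).** If $Y\sim N(\mu,vI)$, then the vectors $Y+\sqrt{mv}\,(\xi_j-\bar\xi)$, for $1\le j\le m$, are independent $N(\mu,mvI)$.

*Proof.* They are jointly Gaussian. The covariance of the $j$-th and $l$-th vectors is $\{v+mv(\mathbf 1\{j=l\}-1/m)\}I=mv\mathbf 1\{j=l\}I$. ∎

**Lemma S2 (Screening by variance).** Let $Y,Y_0,\dots,Y_n$ be independent draws from $\sum_{i\le k}\pi_iN(\mu_i,v_iI)$, where the target is $N(\mu,vI)$. Let $0<\rho\le1/2$, and call component $i$ irregular if $|v_i-v|>\rho v/2$. Write $x\approx_\gamma z$ when $|x-z|^2/(2vd)\in[1-\gamma,1+\gamma]$. Define

$$
\mathcal S_0=\{x:x\approx_{\rho/16}Y_0\},\qquad
\mathcal S=\{x\in\mathcal S_0:x\approx_{\rho/4}Y_j\text{ for all }j\ge1\text{ with }Y_j\in\mathcal S_0\}.
$$

Conditionally on $Y_0$ coming from the target,

$$
\mathbb P(Y\notin\mathcal S\mid Y\text{ from the target})+\mathbb P(Y\in\mathcal S,\ Y\text{ irregular})\le\frac kn+Cne^{-c_0\rho^2d}.
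$$

*Proof.* We use the bound $\mathbb P(|\chi_d^2/d-1|>\gamma)\le2e^{-d\gamma^2/8}$ for $0<\gamma\le1$. Put $\gamma=\rho/16$.

Suppose first that $Y$ comes from the target. For a fixed $z$, let $e_z=vd+|z-\mu|^2$. Then $|Y-z|^2-e_z$ is the sum of $v(\chi_d^2-d)$ and a centred Gaussian with standard deviation $2\sqrt v|z-\mu|\le e_z/\sqrt d$. Thus $|Y-z|^2/e_z\in[1-\gamma,1+\gamma]$, except with probability $Ce^{-c_0\rho^2d}$.

Apply this to both $Y$ and $Y_0$, with each $z=Y_j$, $j\ge1$. Outside an event of probability $Cne^{-c_0\rho^2d}$, every $Y_j\in\mathcal S_0$ satisfies

$$
\frac{|Y-Y_j|^2}{2vd}\in\left[\frac{(1-\gamma)^2}{1+\gamma},\frac{(1+\gamma)^2}{1-\gamma}\right]\subset[1-4\gamma,1+4\gamma].
$$

Also $|Y-Y_0|^2\sim2v\chi_d^2$, so $Y\in\mathcal S_0$ except with probability $2e^{-c_0\rho^2d}$. This bounds the first term.

For the second term, condition on $Y_0$. Let $p_i$ be the probability that a draw comes from component $i$ and lies in $\mathcal S_0$. The probability that $Y\in\mathcal S_0$, while no $Y_j$ with $j\ge1$ from the same component lies in $\mathcal S_0$, is

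$$
\sum_ip_i(1-p_i)^n\le k/n.
$$

Otherwise, $Y\in\mathcal S$ requires $Y\approx_{\rho/4}Y_j$ for some $Y_j$ from the same component. For such a pair, $|Y-Y_j|^2\sim2v_i\chi_d^2$. If $i$ is irregular, the relation forces $|\chi_d^2/d-1|\ge\rho/6$. A union bound over $j$ completes the proof. ∎

**Lemma S3 (Nearest point).** Let $Y\sim N(\mu,s^2I)$ and $\gamma=|c-\mu|-|c'-\mu|>0$. Then

$$
\mathbb P(|Y-c|\le|Y-c'|)\le e^{-\gamma^2/(8s^2)}.
$$

*Proof.* Write $Y=\mu+sZ$. The event implies

$$
2s\langle Z,c-c'\rangle\ge|c-\mu|^2-|c'-\mu|^2\ge\gamma|c-c'|.
$$

Now apply the Gaussian tail bound. ∎

**Lemma S4 (Integrated Fisher divergence).** For $p$ and $q$ as in Section S2.3,

$$
\int_{h^2}^{2h^2}J(p_t\|q_t)\,dt\le\mathrm{KL}(p\|q).
$$

*Proof.* This follows from the relative de Bruijn identity (Lyu, 2009), which we verify in our setting. For $t\in[h^2,2h^2]$, the density $q_t$ is a Gaussian density times a smooth function that is bounded above and below and has bounded derivatives. We may therefore differentiate under the integral and integrate by parts. Both $p_t$ and $q_t$ solve $\partial_t=\frac12\Delta$, where $\Delta$ is the Laplacian. Hence

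$$
\frac d{dt}\mathrm{KL}(p_t\|q_t)=\frac12\int(\Delta p_t)\log\frac{p_t}{q_t}-\frac12\int\frac{p_t}{q_t}\Delta q_t=-J(p_t\|q_t).
$$

Integrate over $t$, and use $0\le\mathrm{KL}(p_t\|q_t)\le\mathrm{KL}(p\|q)$, where the upper bound is the data processing inequality. ∎
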